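\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sn}{\sqrt{n}}
\newcommand{\veps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\title{Binary perceptron: a unique giant web of solutions\\ emerges at the algorithmic threshold}
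\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Typical solutions of the symmetric binary perceptron are isolated, and the success of algorithms is attributed to a rare connected cluster, the wide web. Abbe, Li and Sly constructed such a cluster at small constraint density. They asked whether it is unique and whether it disappears at the algorithmic threshold. We answer both questions, at every margin, when the width of a cluster is measured by its Borsuk--Ulam index. Below a density given by a stochastic control problem, exactly one cluster has width of order $\sn$, and we compute this width to first order. Above that density, all clusters have bounded width. The same density is the threshold for noise-stable algorithms. Below it, a polynomial-time algorithm finds a solution in the giant web, and every stable algorithm that leaves some slack in the margin lands in this same cluster.
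\end{abstract}

\section{Introduction}
The binary perceptron is a model of a single neuron with $\pm1$ weights, whose solution space has been studied in statistical physics since \cite{GD88,KM89}. We consider its symmetric version (SBP), introduced in \cite{APZ19}. Let $G$ be a uniformly random $m\times n$ matrix with entries $\pm1$, where $m=\lfloor\alpha n\rfloor$, and put $A=G/\sn$. For $\kappa'>0$, call $X\in\{\pm1\}^n$ a \emph{$\kappa'$-solution} if
\[
\|AX\|_\infty\le\kappa'.
\]
We fix the density $\alpha$ and a margin $\kappa$, refer to $\kappa$-solutions as \emph{solutions}, and let $n\to\infty$.

At every density below capacity, almost all solutions are isolated \cite{PX21,ALS21}. Stable algorithms cannot reliably find isolated solutions \cite{GHLS26}, and neither can online algorithms \cite{LS26}. The explanation proposed in \cite{BIL15} for the success of algorithms is that they are drawn to rare connected regions. Abbe, Li and Sly \cite{ALS22} proved that for sufficiently small $\alpha$ there is a cluster of diameter $n$, the \emph{wide web}, and that their majority algorithm finds it. They asked whether the threshold for the web equals the threshold for algorithms, and whether there is only one web, shared by different algorithms. These matters have been studied through local entropy and physics methods \cite{BEKZ23,Bar26}, and the first question is recorded as open in \cite{GL26}.

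We prove a giant component theorem for the solution space. Clusters are connected by single flips, as in \cite{ALS22}, and we measure them by a topological refinement of having diameter $n$, which we call \emph{width}. There is a critical margin $\kappa_*(\alpha)$ with the following properties. If $\kappa>\kappa_*(\alpha)$, one cluster has width $(\kappa-\kappa_*(\alpha)+o(1))\sn$ and all others have width $o(\sn)$. If $\kappa<\kappa_*(\alpha)$, all widths are bounded. The transition occurs exactly where stable algorithms begin to fail. Moreover, any two stable algorithms that work with some slack produce solutions joined by a path of single flips. In particular, a cluster of diameter $n$ exists throughout the algorithmic phase.

We do not decide whether additional thin clusters of diameter $n$ exist, on either side of the threshold. With diameter as the only measure, that part of the questions in \cite{ALS22} remains open.

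\subsection{Width and the giant web}
A cluster of diameter $n$ contains a loop that is symmetric under $X\mapsto-X$. One can think of a cluster of large width as containing a symmetric sphere of large dimension. Such a sphere surrounds the origin. We show by Morse theory that it can be approached from the origin by a martingale that diffuses in many directions at every instant. A random matrix cannot be atypical in many directions at once, so an algorithm can imitate this martingale. Thus a wide cluster forces the existence of an algorithm.

For uniqueness, we follow the martingale up to time $t$ and let the algorithm finish. As $t$ decreases from $1$ to $0$, this joins the cluster to the outputs of an algorithm started at the origin. A convexity property of the underlying control problem then joins all these algorithms to each other. A second use of Morse theory turns paths of approximate solutions into paths of exact ones.

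\subsection{The algorithm and topology interplay}
Overlap gap barriers for stable algorithms in the SBP were proved in \cite{GKPX22}. For Gaussian disorder, Huang, Sellke and Sun \cite{HSS26} characterized the power of Lipschitz algorithms by a stochastic control problem; see also \cite{MZ24}. Our threshold is defined by a driftless problem of that kind, and our algorithm is an incremental message passing scheme in the line of \cite{Sub21,Mon19,HSS26}. We claim no novelty for either form, though we use no theorem of these papers. The principle that many orthogonal directions cannot all be atypical appears in \cite{HS23}. Our contribution is the description of the exact clusters of a single instance.

Links between the topology of solution sets and dynamical thresholds were explored heuristically in \cite{Ken24}. Our first Morse argument is the Andreotti--Frankel argument for $p$-convex domains (see \cite{HL11}), applied to a martingale hull similar to that of \cite{LR21}. The matrix estimate adapts the barrier method of \cite{BSS12,SV13}. The rounding potential is inspired by potential function proofs of Spencer's theorem such as \cite{PV23}.

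\section{Results}
\begin{defn}[Cluster]
A cluster is a connected component of the graph in which two solutions are adjacent when they differ in one coordinate. For a cluster $\cC$, let $[\cC]$ be the union of the faces of $[-1,1]^n$ whose vertices all lie in $\cC$.
\end{defn}

\begin{defn}[Width]
Let $Z\subset\bR^n\setminus\{0\}$ be compact and symmetric, that is, $Z=-Z$. Its index $\ind Z$ is the least $k$ for which there is an odd continuous map from $Z$ to the sphere $S^k$. We set $\wid(\cC)=\ind([\cC]\cup-[\cC])$.
\end{defn}

A cluster has diameter $n$ if and only if $\cC=-\cC$, which holds if and only if $\wid(\cC)\ge1$. We next define the threshold.

\begin{defn}[Threshold]
A control consists of Brownian motions $B,B'$ and predictable processes $w\ge0$ and $\sigma$, on arbitrary filtered probability spaces, such that for almost every $t\in[0,1]$,
\begin{equation}\label{eq:budget}
\E w_t^2=1,\qquad \sqrt\alpha\,\|1-\sigma_t\|_{L^2}\le\E w_t .
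\end{equation}
With $X=\int_0^1w\,dB$ and $Y=\int_0^1\sigma\,dB'$, its cost is
\begin{equation}\label{eq:cost}
\big(\E(|X|-1)^2+\alpha\,\E(|Y|-\kappa)_+^2\big)^{1/2}.
\end{equation}
Let $V_{\alpha,\kappa}$ be the infimum of the cost, and put
\[
\alpha_*(\kappa)=\sup\{\alpha:V_{\alpha,\kappa}=0\},\qquad
\kappa_*(\alpha)=\inf\{\kappa:V_{\alpha,\kappa}=0\}.
\]
\end{defn}

\begin{thm}\label{t:web}
For every $\kappa>0$ we have $0<\alpha_*(\kappa)<\infty$, and the following hold.\\
1. Let $\alpha<\alpha_*(\kappa)$. Then $\kappa_*(\alpha)<\kappa$. For every $\veps>0$, with high probability there is a cluster $\cW$ of diameter $n$ with
\[
\Big|\frac{\wid(\cW)}{\sn}-\big(\kappa-\kappa_*(\alpha)\big)\Big|\le\veps ,
\]
and every other cluster has width at most $\veps\sn$.\\
2. Let $\alpha>\alpha_*(\kappa)$. There is $K=K(\alpha,\kappa)$ such that with high probability every cluster has width at most $K$.
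\end{thm}

We call $\cW$ the \emph{giant web}. The next theorem relates it to algorithms.

\begin{defn}[Stable algorithm]
An algorithm is a map $\cA(G,\omega)\in\{\pm1\}^n$, where $\omega$ is independent randomness. It is $\veps$-stable if there is $\eta>0$, independent of $n$, such that
$\|\cA(G,\omega)-\cA(G',\omega)\|_2\le\veps\sn$ with high probability. Here $G'$ is obtained by resampling each entry of $G$ independently with probability $\eta$.
\end{defn}

\begin{thm}\label{t:algo}\text{}\\
1. Let $\alpha<\alpha_*(\kappa)$ and $\kappa_*(\alpha)<\kappa'<\kappa$. For every $\veps>0$ there is an $\veps$-stable polynomial-time algorithm that outputs a $\kappa'$-solution with high probability.\\
2. Let $\alpha<\alpha_*(\kappa)$ and $\kappa'<\kappa$. There is $\veps>0$ such that, if an $\veps$-stable algorithm outputs a $\kappa'$-solution with high probability, then its output lies in $\cW$ with high probability.\\
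3. Let $\alpha>\alpha_*(\kappa)$. There is $\veps>0$ such that no $\veps$-stable algorithm outputs a solution with high probability.
\end{thm}

Parts 2 and 3 place no restriction on running time.

\subsection{Open problems}
\begin{ques}
Are there clusters of diameter $n$ for some $\alpha>\alpha_*(\kappa)$?
\end{ques}
Such clusters would have bounded width. Below the threshold one may hope to improve our bound for the clusters other than $\cW$.
\begin{ques}
For $\alpha<\alpha_*(\kappa)$, is the second largest width bounded?
\end{ques}
Finally, our definition of width relies on the symmetry $X\mapsto-X$.
\begin{ques}
In the asymmetric perceptron, do all stable algorithms with slack land in one cluster?
\end{ques}

\section{Message passing algorithm}
For a vector $v$ of any length, write $\|v\|=\|v\|_2/\sn$, and let $\dist$ be the corresponding distance. Products of vectors are entrywise. We always work on the event $\|A\|_\op\le2+\sqrt\alpha$, which has high probability. Unless stated otherwise, constants $C$ depend only on $\alpha$ and the margins. For $x\in\bR^n$ and $0<\veps\le1$, define
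\[
\ell_\kappa(x)=\Big(\frac1n\sum_i(|x_i|-1)^2+\frac1n\sum_a(|(Ax)_a|-\kappa)_+^2\Big)^{1/2},
\qquad \cN(\kappa,\veps)=\{x:\ell_\kappa(x)<\veps\}.
\]
The loss $\ell_\kappa$ is even and $C$-Lipschitz.

\subsection{Controls and plans}
\begin{lem}\label{l:thr}
We have $\alpha_*(\kappa)>0$. If $\alpha<\alpha_*(\kappa)$, then $\kappa_*(\alpha)<\kappa$.
\end{lem}

We will start the algorithm at arbitrary points, so we need general initial data. For $s\in[0,1]$ and laws $\mu,\nu$ with finite variance, let $V(s,\mu,\nu)$ be the infimum of \eqref{eq:cost} with
\[
X=X_0+s\int_0^1w\,dB,\qquad Y=Y_0+s\int_0^1\sigma\,dB',
\]
where $X_0\sim\mu$ and $Y_0\sim\nu$ are known at time zero. By coupling the initial values, $V$ is $C$-Lipschitz in $s$ and in the Wasserstein distance $W_2$. Write $V(s,x)$ when $\mu,\nu$ are the empirical laws of $x$ and $Ax$. In particular $V(1,0)=V_{\alpha,\kappa}$.

Suppose the inequality in \eqref{eq:budget} fails by at most $e_t$. Multiplying $1-\sigma_t$ by a deterministic factor in $[0,1]$ restores it and changes the cost by at most $(\int e_t^2dt)^{1/2}$. We call this \emph{shrinking}.

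A plan is a discrete control. Let $Z_0,Z_1,\dots$ be independent standard Gaussians. A \emph{plan $\pi$ of complexity $L\ge1$} has $J\le L$ rounds. It consists of functions $w_{j,i}\ge0$ and $\sigma_{j,a}$ of $(Z_0,\dots,Z_{j-1})$, for $j\le J$, $i\le n$, $a\le m$. These are $L$-Lipschitz, bounded by $L$, and satisfy
\begin{equation}\label{eq:plan}
\frac1n\sum_i\E w_{j,i}^2=1,\qquad
\frac1n\sum_a\E(1-\sigma_{j,a})^2\le\theta_j^2,\qquad\text{where }\theta_j=\frac1n\sum_i\E w_{j,i}.
\end{equation}
Note that $\theta_j\ge1/L$. The plan is \emph{even} if all its functions are. Its cost is defined by
\[
\cost(\pi,s,x)^2=\frac1n\sum_i\E\Big(\Big|x_i+\frac s{\sqrt J}\sum_jw_{j,i}Z_j\Big|-1\Big)^2
+\frac1n\sum_a\E\Big(\Big|(Ax)_a+\frac s{\sqrt J}\sum_j\sigma_{j,a}Z_j\Big|-\kappa\Big)_+^2 .
\]
For plans with the same $J$, let
$d(\pi,\pi')^2=\frac1n\sum_{j,i}\sup|w_{j,i}-w'_{j,i}|^2+\frac1n\sum_{j,a}\sup|\sigma_{j,a}-\sigma'_{j,a}|^2$.

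\begin{lem}\label{l:plan}
For every $\delta\in(0,1)$ there are $J,L$ such that the following holds for large $n$. If $V(s,x)\le\delta$, then $\|x\|\le2$, and some plan with $J$ rounds and complexity $L$ has $\cost(\pi,s,x)\le C\delta$. If $(s,x)=(1,0)$, the plan can be taken even.
\end{lem}

The next lemma is the convexity property behind uniqueness.

\begin{lem}\label{l:interp}
Fix $L$ and $\eta>0$, and let $n$ be large. Any two plans $\pi,\pi'$ with $J$ rounds and complexity $L$ are joined by a chain of plans of complexity $2L$ with consecutive distances at most $\eta$. At every $(s,x)$, each plan in the chain has cost at most $\cost(\pi,s,x)+\cost(\pi',s,x)+\eta$.
\end{lem}

\subsection{The algorithm}
The algorithm has parameters $p$ and $R$. Write $[v]$ for $v$ clipped entrywise to $[-R,R]$. The input is a plan and a standard Gaussian seed $\zeta$, made of blocks $\xi_0\in\bR^n$, $\xi_0'\in\bR^m$ and $\zeta^{j,l}\in\bR^n$.
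\begin{itemize}
\item Round $j$. Set $w_j=(w_{j,i}(\xi_{0,i},\dots,\xi_{j-1,i}))_i$ and $\sigma_j=(\sigma_{j,a}(\xi'_{0,a},\dots,\xi'_{j-1,a}))_a$. Let $c=(\sigma_j-1)/\theta_j$, and define from the plan the constants
\[
\gamma=\frac1{n\theta_j}\sum_a\E(\sigma_{j,a}-1),\qquad
\rho=\Big(1-\frac1{n\theta_j^2}\sum_a\E(\sigma_{j,a}-1)^2\Big)^{1/2}.
\]
Starting from $u^1=[\zeta^{j,1}]$ and $h^0=0$, iterate
\begin{equation}\label{eq:amp}
h^l=\big[A(w_ju^l)-\theta_jch^{l-1}\big],\qquad
u^{l+1}=\big[A^T(ch^l)-\gamma w_ju^l+\rho[\zeta^{j,l+1}]\big].
\end{equation}
Put $\xi_j=p^{-1/2}\sum_{l=1}^pu^l$ and $\xi_j'=p^{-1/2}\sum_{l=1}^ph^l$.
\item Output. Return $D_\pi(\zeta)=J^{-1/2}\sum_{j=1}^Jw_j\xi_j$.
\end{itemize}

The guarantee holds for all plans and starting points at once, so these may depend on $G$.

\begin{lem}\label{l:run}
For all $L$ and $\delta>0$ there are $p,R,M$ such that with high probability the following hold for every plan $\pi$ of complexity $L$.\\
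1. $D_\pi$ is bounded by $M$ entrywise, is $M$-Lipschitz in $\zeta$ and in $A$ (for the operator norm), and is odd if $\pi$ is even. If $\pi'$ has the same $J$ and $L$, then $\|D_\pi(\zeta)-D_{\pi'}(\zeta)\|\le M\,d(\pi,\pi')^{1/2}$.\\
2. For all $s\in[0,1]$ and $\|x\|\le2$,
\[
\bP_\zeta\big(\ell_\kappa(x+sD_\pi(\zeta))>\cost(\pi,s,x)+\delta\big)\le e^{-n/M}.
\]
\end{lem}

These four lemmas are proved in Section \ref{s:lemmas}.

\section{Sphere indexed solutions}
We now state the five propositions from which the theorems follow. All maps between topological spaces are continuous. We use these facts about the index \cite[Section 5.3]{Mat03}.
\begin{itemize}
\item An odd map $Z\to Z'$ gives $\ind Z\le\ind Z'$, and $\ind S^k=k$.
\item The index of a symmetric complex avoiding the origin is at most its dimension.
\item (Join inequality.) If the vertices of a symmetric simplicial complex $Z$ are split into two symmetric sets, spanning subcomplexes $Z_1$ and $Z_2$, then $\ind Z\le\ind Z_1+\ind Z_2+1$. Here $\ind\emptyset=-1$.
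\end{itemize}

\subsection{Webs of approximate solutions}
\begin{prop}\label{p:exist}
If $V_{\alpha,\kappa}=0$, then for every $\veps>0$ there is $c>0$ such that with high probability there is an odd map $S^{\lfloor cn\rfloor}\to\cN(\kappa,\veps)$.
\end{prop}

\begin{prop}\label{p:collapse}
If $V_{\alpha,\kappa}>0$, there are $K$ and $\veps>0$ such that with high probability every compact symmetric subset of $\cN(\kappa,\veps)$ has index less than $K$.
\end{prop}

\begin{prop}\label{p:unique}
For all $\alpha,\kappa$ and $\veps'>0$ there are $K$ and $\veps\in(0,\veps')$ such that with high probability any two compact symmetric subsets of $\cN(\kappa,\veps)$ of index at least $K$ are joined by a path in $\cN(\kappa,\veps')$.
\end{prop}

\begin{prop}\label{p:stable}
Suppose that an $\veps$-stable algorithm outputs a $\kappa$-solution with high probability, where $\veps$ is small. For every $K$, with high probability its output lies in the image of an odd map $S^K\to\cN(\kappa,C\veps)$.
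\end{prop}

The last proposition passes from approximate to exact solutions.

\begin{prop}\label{p:round}
Let $0<\kappa_0<\kappa$ and $\delta>0$. There is $\veps>0$ such that with high probability the following hold.\\
1. If there is an odd map $S^{\lfloor\kappa\sn\rfloor}\to\cN(\kappa_0,\veps)$, then some cluster has width at least $(\kappa-\kappa_0-\delta)\sn$.\\
2. Two $\kappa_0$-solutions joined by a path in $\cN(\kappa_0,\veps)$ lie in the same cluster.\\
3. A randomized polynomial-time algorithm turns any $x\in\cN(\kappa_0,\veps)$ into a $(\kappa_0+\delta)$-solution $X$ with $\|X-x\|\le\delta$.
\end{prop}

\subsection{Proof of Theorem \ref{t:web}}
If a face of the cube has dimension $r$ and centre $z$, the maximum of $|(AX)_a|$ over its vertices is $|(Az)_a|+r/\sn$. So all its vertices are solutions if and only if
\begin{equation}\label{eq:face}
\|Az\|_\infty+r/\sn\le\kappa .
\end{equation}
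Hence $[\cC]$ has dimension at most $\kappa\sn$, and $\ell_\kappa=o(1)$ on it. Part 2 now follows from Proposition \ref{p:collapse}.

Let $\alpha<\alpha_*(\kappa)$. By Lemma \ref{l:thr}, $\kappa_*(\alpha)<\kappa$. Propositions \ref{p:exist} and \ref{p:round}(1), with $\kappa_0$ slightly above $\kappa_*(\alpha)$, give the lower bound on the largest width. In particular solutions exist, so $\alpha_*(\kappa)<\infty$ by the first moment bound.

For $\gamma\in(0,\kappa)$, consider the barycentric subdivision of $[\cC]\cup-[\cC]$. Let $Z_\gamma(\cC)$ be the subcomplex spanned by the centres of faces of dimension at least $\gamma\sn$. The remaining centres span a complex of dimension less than $\gamma\sn$. By the join inequality,
\begin{equation}\label{eq:core}
\ind Z_\gamma(\cC)\ge\wid(\cC)-\gamma\sn-1 .
\end{equation}
By \eqref{eq:face} and convexity, every $x\in Z_\gamma(\cC)$ has $\|Ax\|_\infty\le\kappa-\gamma$, so $\ell_{\kappa-\gamma}(x)=o(1)$. If $\kappa-\gamma<\kappa_*(\alpha)$, then Proposition \ref{p:collapse} and \eqref{eq:core} give $\wid(\cC)\le\gamma\sn+O(1)$ for every cluster. This is the upper bound.

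For uniqueness, fix a small $\gamma$ and put $\kappa_0=\kappa-\gamma/2$. Given $x\in Z_\gamma(\cC)$, round its at most $\kappa\sn$ fractional coordinates independently, preserving their means. By Hoeffding's inequality, some outcome is a $\kappa_0$-solution. It lies in $\cC\cup-\cC$, at distance $o(1)$ from $x$.

Suppose that $\cC$ and $\cC'$ both have width at least $2\gamma\sn$, so that both are symmetric. Let $\veps'$ be the tolerance in Proposition \ref{p:round}. By \eqref{eq:core} and Proposition \ref{p:unique}, a path in $\cN(\kappa_0,\veps')$ joins $Z_\gamma(\cC)$ to $Z_\gamma(\cC')$. Two short segments extend it to a path between $\kappa_0$-solutions in $\cC$ and $\cC'$. By Proposition \ref{p:round}(2), $\cC=\cC'$.\qed

\subsection{Proof of Theorem \ref{t:algo}}
Part 3 follows from Propositions \ref{p:stable} and \ref{p:collapse}.

For part 2, choose $\gamma>0$ with $2\gamma<\kappa-\kappa_*(\alpha)$ and $\kappa_0=\kappa-\gamma/2\ge\kappa'$. Take $\veps'$ as above, and take $K$ from Proposition \ref{p:unique}. For small $\veps$, Proposition \ref{p:stable} places the output in a path connected symmetric subset of $\cN(\kappa_0,C\veps)$ of index at least $K$. This set is joined to $Z_\gamma(\cW)$ in $\cN(\kappa_0,\veps')$. As before, Proposition \ref{p:round}(2) shows that the output lies in $\cW$.

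For part 1, pick $\kappa_0\in(\kappa_*(\alpha),\kappa')$ and a plan of small cost at $(1,0)$ for the margin $\kappa_0$. The proof of Lemma \ref{l:plan} describes this plan by finitely many functions, independent of $n$ and $G$ up to rescaling. Compute $D_\pi(\zeta)$ and round it by Proposition \ref{p:round}(3), with $\delta<\min(\veps/3,\kappa'-\kappa_0)$. After resampling, $\|A-A'\|_\op\le C\sqrt\eta$ with high probability. For small $\eta$, Lemma \ref{l:run}(1) shows that $D_\pi(\zeta)$ moves by at most $\veps/3$. So the algorithm is $\veps$-stable.\qed

\section{Proofs of the lemmas and of Proposition \ref{p:exist}}\label{s:lemmas}
\begin{proof}[Proof of Lemma \ref{l:thr}]
We first build a control of cost zero for small $\alpha$. Let $X_t$ be Brownian motion stopped at $\pm1$, with time changed deterministically so that $\E X_t^2=t$. Let $q_t=\bP(|X_t|<1)$. Then $w_t=q_t^{-1/2}\mathbf 1_{|X_t|<1}$, and
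\[
(\E w_t)^2=q_t\ge\E(1-X_t^2)=1-t .
\]
Let $b_j=\kappa(1-2^{-j/2})$ for $j\ge0$. On the interval $[1-4^{-j},1-4^{-j-1})$, take $\sigma=1$ until $|Y_t|=b_j$ and $\sigma=0$ afterwards. For $j\ge1$, Doob's $L^4$ inequality bounds the probability of stopping by $C16^{-j}/(b_j-b_{j-1})^4\le C4^{-j}$. So $\E(1-\sigma_t)^2\le C(1-t)$, where $C$ depends only on $\kappa$. Thus \eqref{eq:budget} holds for small $\alpha$, while $|X_1|=1$ and $|Y_1|\le\kappa$.

Let $(w^0,\sigma^0)$ be this control for the margin $\kappa/2$, valid at a density $\alpha_0$. Choose $\alpha_1>\alpha$ with $V_{\alpha_1,\kappa}=0$, and let $(w^1,\sigma^1)$ be a control of arbitrarily small cost there. Fix $\lambda\in(0,1)$ so small that $\lambda'=\lambda\sqrt{\alpha/\alpha_0}$ satisfies $\lambda'+\sqrt{\alpha/\alpha_1}\le1$. Let $w$ follow $w^0$ with probability $\lambda'$, and $w^1$ otherwise. Let $\sigma=\lambda\sigma^0+(1-\lambda)\sigma^1$, with both driven by the same Brownian motion. The triangle inequality gives \eqref{eq:budget} at density $\alpha$. The cost at the margin $\kappa-\lambda\kappa/2$ is at most the cost of $(w^1,\sigma^1)$.
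\end{proof}

\begin{proof}[Proof of Lemma \ref{l:plan}]
By Jensen's inequality, clipping $x$ to $[-1,1]$ and $Ax$ to $[-\kappa,\kappa]$ moves each by at most $\delta$. Hence $\|x\|\le2$. Now round $s$, the clipped entries and their frequencies to fixed fine grids. This gives a triple $(s',\mu',\nu')$ from a finite list independent of $n$, with $|s-s'|\le\delta$. It also gives label vectors $x',y'$ within $C\delta$ of $x,Ax$, whose entries are atoms of $\mu',\nu'$ with frequencies correct up to $O(1/n)$. In particular $V(s',\mu',\nu')\le C\delta$.

For each listed triple, fix a control within $\delta$ of optimal. Approximate it in $L^2(dt\times\bP)$ by predictable step processes on a grid of mesh $1/J$, common to the whole list. Let $Z_j$ be the normalized Brownian increments. In the sequence $X_0,w_1,Z_1,w_2,\dots$, each $Z_j$ is independent of what precedes it. So its law can be realized with $w_j$ a function of $X_0,|Z_0|,Z_1,\dots,Z_{j-1}$, where $|Z_0|$ supplies the extra randomness. The same holds for $\sigma_j$.

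Approximate these functions in $L^2$ by bounded, Lipschitz, piecewise linear ones, with $w_j>0$. Restore \eqref{eq:budget} by normalizing $w_j$ and shrinking. All of this changes the cost by an arbitrarily small amount. Give each coordinate and each row the functions of its label. Then \eqref{eq:plan} holds up to $o(1)$, and we restore it in the same way.

For $(1,0)$, use the triple $(1,\delta_0,\delta_0)$. Before the Lipschitz approximation, replace each function $f(Z)$ by the even function $f(\sgn(Z_0)Z)$. In law, this multiplies the terminal values by a random sign, so the cost is unchanged. The approximations can then be taken even.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:interp}]
Let $U_i$ be independent and uniform on $(0,1)$, and let $\lambda\in\{0,1/k,\dots,1\}$. Coordinate $i$ uses its functions from $\pi'$ if $U_i\le\lambda$, and from $\pi$ otherwise. Row $a$ uses $(1-\lambda)\sigma_{j,a}+\lambda\sigma'_{j,a}$.

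For a typical choice of the $U_i$, the normalization in \eqref{eq:plan} holds up to $o(1)$, and the new mean is $(1-\lambda)\theta_j+\lambda\theta_j'+o(1)$. By the triangle inequality, the inequality in \eqref{eq:plan} also holds up to $o(1)$. Rescaling $w$ and $1-\sigma$ by factors $1+o(1)$ gives exact plans. Consecutive plans are at distance $O_L(k^{-1/2})$. Before rescaling, the coordinate part of the squared cost is at most the sum of those of $\pi$ and $\pi'$. By convexity, so is the row part. Take $k$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:run}]
Part 1 follows by induction along the computation. Indeed, all vectors that get multiplied are bounded, clipping is odd and $1$-Lipschitz, and $\theta_j,\gamma,\rho^2$ are Lipschitz functions of the plan. By Gaussian concentration, part 2 reduces to bounding the mean loss by $\cost(\pi,s,x)+\delta/2$. We first do this with all clipping removed.

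\emph{One round.} Fix bounded vectors $w,c$ such that
\begin{equation}\label{eq:mom}
\frac1n\Big(\sum_iw_i,\ \sum_iw_i^2,\ \sum_ac_a,\ \sum_ac_a^2\Big)=(\theta_j,\,1,\,\gamma,\,1-\rho^2)+o(1).
\end{equation}
The vectors $u^l,h^l$ are linear in the fresh seeds, with bounded operator norms. We claim that with high probability, simultaneously for all such $w,c$,
\begin{equation}\label{eq:cov}
\frac1n\sum_i\big|\E_\zeta u^l_iu^{l'}_i-\mathbf 1_{l=l'}\big|+\frac1n\sum_a\big|\E_\zeta h^l_ah^{l'}_a-\mathbf 1_{l=l'}\big|=o(1).
\end{equation}
It suffices to test against vectors $\phi$ of signs. The quantity $\frac1n\sum_i\phi_i\E_\zeta u^l_iu_i^{l'}$, like its analogue for $h$, is a bounded combination of normalized traces of words in $A$, $A^T$ and bounded diagonal matrices.

By \cite[Theorem 1]{MS12}, the unnormalized trace of a fixed word of length $k$ deviates from its mean by $t$ with probability at most $C_k\exp(-c_k\min\{t^2,nt^{2/k}\})$. For $t=n^{3/4}$, this permits a union bound over all diagonal matrices of signs. By multilinearity, the normalized traces are then within $o(1)$ of their means for all bounded diagonal matrices. These means change by $o(1)$ if $G$ is made Gaussian, because at leading order only walks traversing each edge of a tree twice contribute.

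So we may take $G$ Gaussian and $w,c,\phi$ deterministic, and pass to a subsequence on which the scalar parameters converge. Given the seeds, \eqref{eq:amp} is an approximate message passing iteration. Its functions are $e_1=w\zeta^{j,1}$, $e_l(z)=w(z+\rho\zeta^{j,l})$ for $l>1$, and $g(h)=ch$. Its Onsager coefficients are the correct ones by \eqref{eq:mom}.

We apply state evolution \cite[Theorem 1 and Corollary 2]{BMN20}. It states that, against pseudo-Lipschitz test functions, $h^l$ and $z^l=u^l-\rho\zeta^{j,l}$ behave like centred Gaussian vectors with i.i.d.\ coordinates. The covariance of $h^l,h^{l'}$ is $\lim\frac1n\E\langle e_l,e_{l'}\rangle$, and that of $z^{l+1},z^{l'+1}$ is $\lim\frac1n\E\langle g(h^l),g(h^{l'})\rangle$. By induction these equal $\mathbf 1_{l=l'}$ and $(1-\rho^2)\mathbf 1_{l=l'}$. Since $\|A\|_\op$ has bounded moments, expectations converge too, and \eqref{eq:cov} follows. The cited theorem excludes the case $\rho\to1$. In that case $u^l=\zeta^{j,l}+o(1)$ and $h^l=A(w\zeta^{j,l})+o(1)$ in mean square, and \eqref{eq:cov} is immediate.

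\emph{All rounds.} We show by induction on $j$ that, for uniformly bounded and Lipschitz $f_i$,
\begin{equation}\label{eq:lln}
\frac1n\sum_if_i(\xi_{0,i},\dots,\xi_{j,i})-\frac1n\sum_i\E f_i(Z_0,\dots,Z_j)\to0
\end{equation}
in probability over $\zeta$, uniformly in the plan, and likewise for the rows. The statement for $j-1$ gives \eqref{eq:mom} in round $j$. Given the past, $\xi_j$ is then centred Gaussian with bounded covariance operator. By \eqref{eq:cov}, its coordinate variances are close to $1$ on average. So the conditional mean of the first sum is as required, and its conditional variance is $O(1/n)$ by the Gaussian Poincar\'e inequality.

Fourth moments are bounded, so \eqref{eq:lln} extends to the quadratic functions in the cost. Large entries of $x$ and $Ax$ do no harm. Indeed, after subtracting the value at zero displacement, entries exceeding $T$ contribute $O(1/T)$ in total.

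Summing the first equation in \eqref{eq:amp} over $l$ gives
\[
A(w_j\xi_j)=\sigma_j\xi_j'-p^{-1/2}(\sigma_j-1)h^p ,
\]
and $\E\|h^p\|^2\to\alpha$. Hence the mean loss is at most $\cost(\pi,s,x)+O_L(p^{-1/2})+o(1)$. Fix $p$ large.

\emph{Clipping.} Every unclipped coordinate is conditionally a centred Gaussian of bounded variance. So each clipping introduces a mean square error $e^{-\Omega(R^2)}$. The later steps amplify it by at most a fixed power of $R$. Take $R$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
We use Milman's net argument. Lemmas \ref{l:plan} and \ref{l:run} give an odd $M$-Lipschitz map $D_\pi$ with $\bP_\zeta(\ell_\kappa(D_\pi(\zeta))>\veps/2)\le e^{-n/M}$. Let $\Gamma$ be a Gaussian matrix whose $\lfloor cn\rfloor+1$ columns are independent seeds. With high probability $\|\Gamma\|_\op=O(\sn)$, so $u\mapsto\ell_\kappa(D_\pi(\Gamma u))$ is $O(1)$-Lipschitz on the unit sphere. For small $c$, a union bound over a net of size $e^{O(cn)}$ shows that it is below $\veps$ everywhere.
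\end{proof}

\section{Proof of Propositions \ref{p:collapse} and \ref{p:unique}}
\subsection{From index to martingales}
A \emph{$K$-martingale} is a process $z_t=\sqrt{n/K}\int_0^tP_u\,dW_u$. Here $W$ is a Brownian motion in $\bR^n$, and $P$ is a predictable functional of $W$ with values in the orthogonal projections of rank $K$. Thus $\|z_t\|^2-t$ is a martingale.

\begin{lem}\label{l:morse}
Let $Z\subset\cN(\kappa,\veps)$ be compact and symmetric with $\ind Z\ge K\ge1$. Some $K$-martingale satisfies $\E\dist(z_1,Z)^2\le C(\veps+K^{-1/2})$.
\end{lem}
\begin{proof}
Let $U(x)=\inf\E\dist(x+z_\tau,Z)^2$, over $K$-martingales and bounded stopping times. The function $U$ is even and vanishes on $Z$, and $\sqrt U$ is $1$-Lipschitz. For every rank $K$ projection $P$ and every $t>0$,
\[
U(x)\le\E\,U(x+PW_t).
\]
To see this, use the constant projection $P$ first and then continue almost optimally. By continuity, finitely many continuations suffice on a large ball, and we stop outside the ball.

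Let $\tilde U$ be the convolution of $U$ with a smooth even kernel of small support. It satisfies the same inequality. Letting $t\to0$ gives $\Tr(P\nabla^2\tilde U)\ge0$ for all $P$. So for $\beta>0$, the Hessian of $F=\tilde U+\beta\|x\|^2$ has fewer than $K$ nonpositive eigenvalues everywhere.

Suppose $U(0)>0$. For a narrow kernel and small $\beta$, there is a regular value $a$ with $\max_ZF<a<F(0)$. The set $\Omega=\{F\le a\}$ is a compact symmetric manifold with boundary that contains $Z$ and avoids $0$. Perturb $F$ to a Morse function on $\Omega/\pm$. Its critical points have index at most $K-1$, so $\Omega/\pm$ has the homotopy type of a complex of dimension at most $K-1$ \cite{Mil63}. The double cover $\Omega\to\Omega/\pm$ is therefore classified by a map to $\bR P^{K-1}$. This map lifts to an odd map $\Omega\to S^{K-1}$, contradicting $\ind Z\ge K$.

Hence $U(0)=0$, and we may choose $z,\tau$ with $\E\dist(z_\tau,Z)^2\le\veps^2$. Points of $Z$ have norm within $\veps$ of $1$. So $\E\tau=\E\|z_\tau\|^2\le9$ and $\E\big|\|z_\tau\|^2-1\big|\le8\veps$. The martingale $\|z_t\|^2-t$ has quadratic variation at most $\frac4K\int_0^t\|z_u\|^2du$. The Burkholder--Davis--Gundy and Doob inequalities give
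\[
\E\big|\|z_\tau\|^2-\tau\big|\le CK^{-1/2}\,\E\Big[\sqrt\tau\sup_{u\le\tau}\|z_u\|\Big]\le CK^{-1/2}.
\]
Therefore $\E\|z_1-z_\tau\|^2=\E|1-\tau|\le C(\veps+K^{-1/2})$.
\end{proof}

\subsection{A bound for all subspaces}
For a projection $P$ of rank $K$, define the volatilities
\begin{equation}\label{eq:vol}
w_i=\Big(\frac nKP_{ii}\Big)^{1/2},\qquad\sigma_a=\Big(\frac nK(APA^T)_{aa}\Big)^{1/2},\qquad\theta=\frac1n\sum_iw_i\le1 .
\end{equation}

\begin{lem}\label{l:budget}
For every $\delta>0$ there is $K_0$ such that with high probability every projection of rank $K\ge K_0$ satisfies $\|(1-\sigma)_+\|\le\theta+\delta$.
\end{lem}
\begin{proof}
Fix a small $h>0$. Consider vectors $b\in\bR^n$ and $d\in\bR^m$ with entries in $h\mathbb Z\cap[0,3/h]$, such that $b_i>0$ and $\sum_i1/b_i\le n$. There are $e^{O_h(n)}$ such pairs. We claim that for some $R=R(h)$, with high probability each pair admits a matrix $N\succeq0$ with $\Tr N\le R$ and
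\begin{equation}\label{eq:psd}
\diag(b)+A^T\diag(d)A+N\succeq\Big(\frac1n\sum_a\frac{d_a}{1+d_a}-Ch\Big)I .
\end{equation}

Let $g_a$ be the rows of $G$. Put $H_0=\diag(b)$ and $H_a=H_{a-1}+\frac{d_a}ng_ag_a^T-s_aI$, with shifts $s_a\in[0,1/n]$ to be chosen. We maintain the property that some $N\succeq0$ with $\Tr N\le R$ has $H_a+N\succ0$ and $\Tr(H_a+N)^{-1}\le n$. It holds for $a=0$.

Suppose it holds for $H=H_{a-1}$. Let $B$ be obtained by raising all eigenvalues of $H$ below a level $\lambda$ up to $\lambda$, where $\Tr(B-H)=R$. In an eigenbasis of $H$ we have $\Tr(H+N)^{-1}\ge\sum_i1/(H_{ii}+N_{ii})$. By convexity, this sum is smallest for $N=B-H$. So $B\succ0$ and $\Tr B^{-1}\le n$.

Since $H\succeq-\alpha I$ and $\lambda\le\Tr B/n=O_h(1)$, the eigenvalue $\lambda$ of $B$ has multiplicity $r\ge c_hR$. We take $R$ large enough that $r\ge1/h$. For $Q=B^{-1}$ and $Q=B^{-2}$ we then have $\|Q\|_\op\le\Tr Q/r$. Call row $a$ \emph{good} if $|g_a^TQg_a-\Tr Q|\le h\Tr Q$ for both. By the Hanson--Wright inequality, given the earlier rows it is bad with probability at most $4e^{-ch^2r}$.

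For a bad row take $s_a=0$, which preserves the property. For a good row take $s_a=(1-h)^4d_a/(n(1+d_a))$. As $s_a\le1/n\le\lambda/r$, we have $(1-h)B\preceq B-s_aI\preceq B$. So the shift raises the trace of the inverse by at most $s_a\Tr B^{-2}/(1-h)$. By the Sherman--Morrison formula, the rank one term then lowers it by at least
\[
\frac{(d_a/n)(1-h)\Tr B^{-2}}{1+d_a(1+h)/(1-h)}\ge\frac{s_a\Tr B^{-2}}{1-h}.
\]
The property is again preserved.

The probability of more than $hn$ bad rows is at most $2^m(4e^{-ch^2c_hR})^{hn}$. For large $R$ this beats the number of pairs $(b,d)$. Then $H_m+N\succ0$ gives \eqref{eq:psd}.

Multiplying \eqref{eq:psd} by $P/K$ and taking traces gives
\[
\frac1n\sum_a\Big(\frac{d_a}{1+d_a}-d_a\sigma_a^2\Big)\le\frac1n\sum_ib_iw_i^2+\frac RK+Ch .
\]
Let $d_a$ be $\min\{(1/\sigma_a-1)_+,1/h\}$ rounded down to $h\mathbb Z$. Each summand on the left is then at least $(1-\sigma_a)_+^2-3h$. Let $\hat w_i=\min\{w_i+h,1/h\}$, whose mean is $\hat\theta\le\theta+h$. Let $b_i$ be $\hat\theta/\hat w_i$ rounded up. Since $w_i^2/\hat w_i\le w_i+hw_i^2$, the first term on the right is at most $(\theta+h)^2+h$. So $\|(1-\sigma)_+\|^2\le\theta^2+Ch+R/K$, which proves the lemma.
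\end{proof}

\subsection{From martingales to controls}
\begin{lem}\label{l:control}
For every $\delta>0$ there is $K_0$ such that with high probability, for all $K\ge K_0$, all $K$-martingales $z$ and all $(s,x)$,
\[
V(s,x)\le2\big(\E\,\ell_\kappa(x+sz_1)^2\big)^{1/2}+\delta .
\]
\end{lem}
\begin{proof}
Fix a small $h>0$, and let $w_i(t),\sigma_a(t),\theta(t)$ be given by \eqref{eq:vol} for $P_t$. Choose a uniform coordinate $i$ at time zero. On an enlarged space, $z_{t,i}=\int_0^tw\,dB$ with $w_t=w_i(t)$. Hence $\E w_t^2=1$ and $\E w_t=\E\theta(t)$. This is the first half of the control.

For the rows, put $y=Az$ and $c_a=1/\max\{\sigma_a,\sigma_a^2,h\}$. Using fresh independent Brownian motions $W'_a$, define
\[
dB_a=c_a\,dy_a+(1-c_a^2\sigma_a^2)^{1/2}\,dW'_a .
\]
Each $B_a$ is a Brownian motion. We have $d\langle y_a,B_a\rangle=r_a\,dt$, where $r_a=c_a\sigma_a^2$ satisfies
\[
0\le1-r_a\le(1-\sigma_a)_++h .
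\]
By Lemma \ref{l:budget} we may assume $\|1-r(t)\|\le\theta(t)+Ch$ at all times.

Let $\bar\sigma_a$ be the predictable projection of $r_a$ onto the filtration of $B_a$. Testing against stochastic integrals of $B_a$ shows that $\E[y_a(1)\mid B_a]=\int_0^1\bar\sigma_a\,dB_a$. The second half of the control is $(\bar\sigma_a,B_a)$ for a uniform row $a$. By Jensen's inequality, the cost is at most $2(\E\ell_\kappa(x+sz_1)^2)^{1/2}$. It remains to check \eqref{eq:budget} up to a small error.

The matrix $(d\langle B_a,B_{a'}\rangle/dt)_{a,a'}$ has operator norm at most $\Lambda=1+Cn/(Kh^2)$. By It\^o's representation theorem, any square integrable functionals $F_a$ of $B_a$ therefore satisfy
\[
\mathrm{Var}\Big(\sum_aF_a\Big)\le\Lambda\sum_a\mathrm{Var}(F_a).
\]
Fix $t$, and let $v=(1-\bar\sigma_a(t))_a\in[0,1]^m$ and $q^2=\E\|v\|^2$. Taking $F_a=v_a^2$ gives
\[
\E(\|v\|-q)^2\le\E\big|\|v\|^2-q^2\big|\le(\alpha\Lambda/n)^{1/2}\le h^2
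\]
for large $K$ and $n$. Since $\E v_a^2=\E[v_a(1-r_a(t))]$, the Cauchy--Schwarz inequality yields
\[
q^2\le\E\big[\|v\|(\theta(t)+Ch)\big]\le q\,\E\theta(t)+Ch .
\]
So $q\le\E\theta(t)+C\sqrt h$, and \eqref{eq:budget} holds up to $C\sqrt h$. Shrinking completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:collapse}]
Suppose $Z\subset\cN(\kappa,\veps)$ has index at least $K$. Lemmas \ref{l:morse} and \ref{l:control} give $V_{\alpha,\kappa}\le C(\veps+K^{-1/2})^{1/2}+\delta$. This is false for small $\veps,\delta$ and large $K$.
\end{proof}

\subsection{Connecting two webs}
\begin{proof}[Proof of Proposition \ref{p:unique}]
Let $\delta$ be a sufficiently small constant multiple of $\veps'$. Take $J,L$ from Lemma \ref{l:plan}, and call its constant $C_1\ge1$. Apply Lemma \ref{l:run} with $2L$ and $\delta$. Call $(\pi,s,x)$ \emph{good} if $\pi$ has $J$ rounds and complexity $2L$, $\|x\|\le2$, and $\cost(\pi,s,x)\le5C_1\delta$. Its \emph{output} is $x+sD_\pi(\zeta)$.

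Take a good triple and independent seeds $\zeta,\zeta'$. Each point of the arc $\zeta\cos\phi+\zeta'\sin\phi$, $0\le\phi\le\pi/2$, is a standard Gaussian seed. By Lemma \ref{l:run} on a fixed finite grid of $\phi$, the loss stays below $(5C_1+2)\delta$ on the whole arc with probability $1-o(1)$. So two independent outputs lie in the same component of the open set $\cN(\kappa,\veps')$ with probability $1-o(1)$. Hence one component $\cU(\pi,s,x)$ contains the output with probability $1-o(1)$, uniformly over good triples. If the outputs of two good triples are within $\delta$ for every seed, they are typically joined by a segment in $\cN(\kappa,\veps')$, and the components agree.

Now let $V(s,x)\le\delta$. Define $\cU(s,x)=\cU(\pi,s,x)$ for any plan with $J$ rounds, complexity $L$ and cost at most $2C_1\delta$. By Lemma \ref{l:interp} with small $\eta$, and Lemma \ref{l:run}(1), this does not depend on $\pi$. Lemma \ref{l:plan} supplies a plan of cost at most $C_1\delta$, which also serves at all nearby $(s',x')$. Thus
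\begin{equation}\label{eq:local}
\cU(s,x)\text{ is locally constant on }\{V\le\delta\},\qquad\text{and}\qquad x\in\cU(0,x).
\end{equation}

Let $Z\subset\cN(\kappa,\veps)$ have index at least $K$. Take $z$ from Lemma \ref{l:morse}, so that $\E\dist(z_1,Z)^2\le\beta:=C(\veps+K^{-1/2})$. By Doob's inequality, with probability at least $1/2$,
\[
\E\big[\dist(z_1,Z)^2\mid\mathcal F_t\big]\le2\beta\qquad\text{for all }t\in[0,1].
\]
Given $\mathcal F_t$, we have $z_1=z_t+\sqrt{1-t}\,z'_1$ for a $K$-martingale $z'$. Take $\veps$ small and $K$ large. On the event above, Lemma \ref{l:control} gives $V(\sqrt{1-t},z_t)\le\delta$ almost surely for all rational $t$, and then for all $t$ by continuity.

Fix one such path. It runs from $(1,0)$ to $(0,z_1)$ inside $\{V\le\delta\}$, so \eqref{eq:local} gives $z_1\in\cU(1,0)$. Since $\dist(z_1,Z)^2\le2\beta$, the set $Z$ meets $\cU(1,0)$. This component does not depend on $Z$.
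\end{proof}

\section{Proof of Propositions \ref{p:round} and \ref{p:stable}}
Fix $\Delta=\min\{\delta,\kappa-\kappa_0\}/6$. For $p\in[-1,1]^n$, write $\tau(p)=1-\|p\|^2$.

\subsection{Repairing the constraints}
Let $\Pi$ be the Euclidean projection onto the polytope $\{p\in[-1,1]^n:\|Ap\|_\infty\le\kappa_0+\Delta\}$. It is odd and continuous, and it fixes $\kappa_0$-solutions.

\begin{lem}\label{l:kashin}
With high probability, for small $\veps$, every $x\in\cN(\kappa_0,\veps)$ has $\|\Pi x-x\|\le C\veps$ and $\tau(\Pi x)\le C\veps$.
\end{lem}
\begin{proof}
We use a standard Kashin-type bound: for some $c>0$, with high probability,
\begin{equation}\label{eq:kashin}
\|A^Tu\|_1+\|u\|_1\ge c\sn\,\|u\|_2\qquad\text{for all }u\in\bR^m .
\end{equation}
To prove it, we may restrict to $\|u\|_2=1$ and $\|u\|_1\le c\sn$. Let $f(u)=\frac1n\sum_i\min\{|(G^Tu)_i|,1\}$. By the Paley--Zygmund inequality, $\E f(u)$ is at least an absolute constant. Symmetrization and contraction give
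\[
\E\sup_u|f(u)-\E f(u)|\le4n^{-1/2}\,\E\sup_u\langle u,A\mathbf 1\rangle\le C\sqrt c ,
\]
where we split the entries of $A\mathbf 1$ at the level $c^{-1/2}$. The supremum is concentrated, by bounded differences over the columns. Since $\|A^Tu\|_1\ge\sn f(u)$, this proves \eqref{eq:kashin} for small $c$.

By duality, every $e\in\bR^m$ can be written as $Av+e'$ with $\|v\|_\infty,\|e'\|_\infty\le\|e\|/c$. Let $X$ be a vertex nearest to $x$. Then $AX=y+e$ with $\|y\|_\infty\le\kappa_0$ and $\|e\|\le C\veps$. The point $(X-v)/(1+\|v\|_\infty)$ lies in the polytope and is within $C\veps$ of $x$. Both claims follow.
\end{proof}

\subsection{Pushing spheres towards the vertices}
For $\lambda>0$, let
\[
Q_\lambda=\{p\in[-1,1]^n:\ \|Ap\|_\infty\le\kappa_0+3\Delta,\ \tau(p)\le3\lambda/\sn\}.
\]

\begin{lem}\label{l:push}
There is $\veps>0$ such that for each $\lambda>0$, with high probability the following hold. If $k<\lambda\sn/2-1$ and there is an odd map $S^k\to\cN(\kappa_0,\veps)$, then there is an odd map $S^k\to Q_\lambda$. Two $\kappa_0$-solutions joined by a path in $\cN(\kappa_0,\veps)$ are joined by a path in $Q_\lambda$.
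\end{lem}
\begin{proof}
Let $\tau_0=\lambda/\sn$ and $b(\tau)=\kappa_0+3\Delta-\Delta\sqrt{\tau+\tau_0}$. Define the $2m$ slacks $u_{a,\pm}=b(\tau(p))\mp(Ap)_a$. Where they are all positive, put
\[
\Psi(p)=\frac1n\sum_{a,\pm}u_{a,\pm}^{-4}.
\]
Let $\eta=\eta(\alpha,\Delta)$ be small. By Lemma \ref{l:kashin}, for small $\veps$ all points of $\Pi\cN(\kappa_0,\veps)$ have $\tau\le\eta$ and $\Psi\le\Psi_0:=2\alpha\Delta^{-4}$.

Write $p_i=\sin\phi_i$ and regard $\tau,\Psi$ as smooth functions on the torus. We lift points of the cube by $\arcsin$. Choose a regular value $\Psi_1\in(\Psi_0,2\Psi_0)$ of $\Psi$, and define on $\{\Psi<\Psi_1\}$
\[
F=\tau+\frac\beta{\Psi_1-\Psi}.
\]
This function is even and has compact sublevel sets. At a critical point, $\beta(\Psi_1-\Psi)^{-2}\nabla\Psi=-\nabla\tau$. Since $\nabla\Psi\ne0$ near $\{\Psi=\Psi_1\}$, the term $\beta/(\Psi_1-\Psi)$ tends to zero uniformly over critical points as $\beta\to0$. Choose $\beta>0$ so that it is below $\tau_0$ at all critical points and on $\{\Psi\le\Psi_0\}$.

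Consider a critical point with $2\tau_0\le F\le3\eta$, so that $\tau_0\le\tau\le3\eta$. Let $I=\{i:|p_i|<1\}$; then $|I|\ge n\tau$. We vary only the coordinates in $I$, for which the $p_i$ are local coordinates. Let $v$ be supported on $I$ and orthogonal to $p$. Then $\partial_v\tau=0$, and $\partial_v\Psi=0$ by criticality. So $\partial_v^2F<0$ whenever $v\neq0$ and $\partial_v^2\Psi\le0$. With $S=\frac1n\sum u_{a,\pm}^{-5}$, we compute
\[
\partial_v^2\Psi=\frac{20}n\sum_{a,\pm}u_{a,\pm}^{-6}(Av)_a^2-8|b'(\tau)|\,S\,\|v\|^2 .
\]

Let $u_*=(\tau/(4\Psi_1))^{1/4}$. At most $n\tau/4\le|I|/4$ slacks are below $u_*$, and we require $(Av)_a=0$ for their rows. The remaining terms of the sum form a nonnegative quadratic form on $\bR^I$ with trace at most $20S|I|/(nu_*)$. We also require $v$ to be orthogonal to its top $\lfloor|I|/4\rfloor$ eigenvectors. This leaves a subspace of dimension at least $|I|/2-1$. Since $|b'(\tau)|\ge\Delta/(3\sqrt\tau)$, on this subspace
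\[
\partial_v^2\Psi\le\Big(80\Big(\frac{4\Psi_1}\tau\Big)^{1/4}-\frac{8\Delta}{3\sqrt\tau}\Big)S\|v\|^2\le0
\]
if $\eta$ is small. So the Hessian of $F$ has at least $\lambda\sn/2-1$ negative eigenvalues.

Pick regular values $a\in(2\tau_0,3\tau_0)$ and $a'\in(2\eta,3\eta)$. The map $\phi\mapsto-\phi$ acts freely on $\{F\le a'\}$, because its fixed points have $\tau=1$. Perturb $F$ to a Morse function on the quotient between these two levels. Then, up to homotopy, $\{F\le a'\}/\pm$ is obtained from $\{F\le a\}/\pm$ by attaching cells of dimension at least $\lambda\sn/2-1$ \cite{Mil63}.

Our sphere or path is mapped into $\{F\le a'\}$ by $\arcsin\circ\,\Pi$. By cellular approximation, the induced map on $\bR P^k$ is homotopic to a map into $\{F\le a\}/\pm$. Lifting the homotopy gives an odd map $S^k\to\{F\le a\}$. Likewise, cells of dimension at least two do not merge components, and the $\kappa_0$-solutions lie in $\{F\le a\}$. Finally, $\sin$ maps $\{F\le a\}$ into $Q_\lambda$.
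\end{proof}

\subsection{Proof of Proposition \ref{p:round}}
For $p\in Q_\lambda$, let $\hat p$ be $2p$ clipped to $[-1,1]^n$. The map $p\mapsto\hat p$ is odd and continuous, and it fixes vertices. Every point $y$ of the smallest face containing $\hat p$ has $|y_i-p_i|\le2(1-p_i^2)$. Hence
\begin{equation}\label{eq:snap}
\|y-p\|_1\le6\lambda\sn .
\end{equation}

\emph{Part 2.} Take $\lambda=\Delta/6$. By \eqref{eq:snap}, all vertices of this face are $(\kappa_0+4\Delta)$-solutions. So the path from Lemma \ref{l:push} is mapped into $\bigcup_\cC[\cC]$. The sets $[\cC]$ are compact and disjoint, so its endpoints lie in one cluster.

\emph{Part 1.} Take $\lambda=3\kappa$, $k=\lfloor(\kappa-\kappa_0-5\Delta)\sn\rfloor$ and $T=\lceil n^{1/4}\rceil$. We first show that with high probability, every $e$ with $\|e\|_1\le6\lambda\sn$ and $\|e\|_\infty\le2$ has $|(Ae)_a|>\Delta$ for fewer than $T$ rows. Otherwise, a signed sum $g$ of $T$ rows of $G$ has $\langle g,e\rangle>T\Delta\sn$. Then $|g_i|>T\Delta/(12\lambda)$ for at least $\Delta\sn/4$ coordinates. By Hoeffding's inequality and a union bound, this has probability at most $(2m)^T(2ne^{-cT})^{\Delta\sn/4}=o(1)$.

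Lemma \ref{l:push} gives an odd map $p:S^k\to Q_\lambda$. Take the union of the smallest faces containing the points $\hat p(u)$, and let $Z$ be its $k$-skeleton. Cellular approximation in the quotient gives an odd map $S^k\to Z$, so $\ind Z\ge k$. By \eqref{eq:snap}, each $y\in Z$ has fewer than $T$ rows with $|(Ay)_a|>\kappa_0+4\Delta$.

Subdivide $Z$ barycentrically. Call a centre $z$ \emph{bad} if $\|Az\|_\infty>\kappa_0+5\Delta$. Label it by the signed basis vector $\sgn((Az)_a)\,\mathbf e_a\in\bR^m$, where $a$ is the first offending row. Split the bad centres into $O(1)$ groups, so that within a group the dimensions of the faces differ by at most $\Delta\sn$.

Two adjacent centres of one group satisfy $\|Az-Az'\|_\infty\le\Delta$. So a simplex within a group carries fewer than $T$ distinct labels, and no two are opposite. The labels thus define an odd simplicial map into the $T$-skeleton of the boundary of the cross-polytope. Each group therefore spans a complex of index at most $T$.

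By the join inequality, the centres that are not bad span a complex of index at least $k-O(T)$. By \eqref{eq:face}, this complex lies in $\bigcup_\cC[\cC]$. The index of a disjoint union of symmetric sets is the largest of their indices. So some cluster has width at least $k-O(T)\ge(\kappa-\kappa_0-\delta)\sn$.

\emph{Part 3.} Compute $p=\Pi x$ by convex programming, and round binary digits as in \cite{LSV86}. By \cite{LM15}, any $r$ columns of $G$ can be signed in randomized polynomial time so that their sum has sup norm $O(\sqrt{r\log(2+m/r)})\le C(nr)^{1/4}$.

Write $p_i=\epsilon_i(1-d_i)$ with $\epsilon_i=\pm1$ and $d_i\in[0,1]$. Then $\sum_id_i\le n\tau$, where $\tau=\tau(p)\le C\veps$. Round each $d_i$ down to a multiple of $2^{-j_0}$, where $j_0=\lceil\log_2n\rceil$. For $j=j_0,\dots,0$, consider the coordinates where $d_i$ is an odd multiple of $2^{-j}$. Change these $d_i$ by $\pm2^{-j}$ according to a signing of the corresponding columns multiplied by $\epsilon_i$. Choose the overall sign so that $\sum_id_i$ does not increase.

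At most $2^jn\tau$ coordinates move at step $j$, and at the end $d_i\in\{0,2\}$. We reach a vertex $X$ with $\|X-p\|^2\le4\tau$ and
\[
\|A(X-p)\|_\infty\le n^{-1/2}+C\sum_{j\ge0}2^{-j}(2^j\tau)^{1/4}\le n^{-1/2}+C\tau^{1/4}.
\]
For small $\veps$ this proves the claim.\qed

\subsection{Proof of Proposition \ref{p:stable}}
We run the algorithm on many re-signed copies of the same instance. By Markov's inequality we may condition on a typical $\omega$, so assume that $\cA$ is deterministic.

Let $\hat\cA(S)$, for $S\subset[m]\times[n]$, be its Fourier--Walsh coefficients. Stability gives
\[
2\sum_S\|\hat\cA(S)\|^2\big(1-(1-\eta)^{|S|}\big)\le\veps^2+o(1).
\]
So the sets with $|S|>1/\eta$ carry mass at most $\veps^2$. Define the \emph{weight} of a row or column as the sum of $\|\hat\cA(S)\|^2$ over the sets with $|S|\le1/\eta$ that meet it. The weights sum to at most $2/\eta$. Call a row or column \emph{heavy} if its weight exceeds $n^{-1/4}$, and \emph{light} otherwise. Only $O(n^{1/4})$ are heavy.

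Fix $u_0\in S^K$. Attach an independent standard Gaussian vector $g\in\bR^{K+1}$ to each row and each column. For $u\in S^K$, let $r_a(u)$ and $c_i(u)$ be the corresponding signs $\sgn\langle g,u\rangle\sgn\langle g,u_0\rangle$. Put $G(u)_{ai}=r_a(u)c_i(u)G_{ai}$ if $a$ and $i$ are both light, and $G(u)_{ai}=G_{ai}$ otherwise. Let
\[
X(u)=c(u)\,\cA(G(u)).
\]
Then $X(-u)=-X(u)$ and $X(u_0)=\cA(G)$.

For fixed $u$, the matrix $G(u)$ is uniform and independent of the signs. So $\cA(G(u))$ is a solution for $G(u)$ with high probability. In that case every light row has $|(AX(u))_a|\le\kappa+O(n^{-1/4})$. For a heavy row, $(AX(u))_a$ has second moment at most $\kappa^2+1$ given $G(u)$, because the $c_i(u)$ are i.i.d. Hence $\ell_\kappa(X(u))=o(1)$ with high probability.

Let $u,v$ be at angle at most $\pi\eta\veps^2/8$. Each sign differs between $u$ and $v$ independently, with probability at most $\eta\veps^2/8$. By Chebyshev's inequality, with high probability $\|c(u)-c(v)\|\le\veps$, and the light rows and columns whose signs differ have total weight at most $\veps^2$. Fix such signs, and let $f(G)=\|\cA(G(u))-\cA(G(v))\|$. Parseval's identity gives $\E f^2\le8\veps^2$, so $\bP(f\le4\veps)\ge1/2$.

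By stability, $|f(G)-f(G')|\le2\veps$ with high probability. Reverse hypercontractivity \cite{MORSS06} states that $\bP(G\in E,\,G'\in E')$ is bounded away from zero whenever $\bP(E)$, $\bP(E')$ and $\eta$ are. Taking $E=\{f\le4\veps\}$ and $E'=\{f>6\veps\}$ shows that $f\le6\veps$ with high probability. So $\|X(u)-X(v)\|\le7\veps$ with high probability.

Take a fixed symmetric triangulation of $S^K$ that has $u_0$ as a vertex and edges this short. With high probability the estimates hold at all its vertices and edges. The piecewise linear extension of $X$ is then an odd map into $\cN(\kappa,C\veps)$.\qed

\begin{thebibliography}{MORSS06}\small
\bibitem[ALS21]{ALS21} E. Abbe, S. Li, A. Sly. Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron. FOCS 2021.
\bibitem[ALS22]{ALS22} E. Abbe, S. Li, A. Sly. Binary perceptron: efficient algorithms can find solutions in a rare well-connected cluster. STOC 2022, arXiv:2111.03084.
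\bibitem[APZ19]{APZ19} B. Aubin, W. Perkins, L. Zdeborov\'a. Storage capacity in symmetric binary perceptrons. J. Phys. A, 2019.
\bibitem[BIL+15]{BIL15} C. Baldassi, A. Ingrosso, C. Lucibello, L. Saglietti, R. Zecchina. Subdominant dense clusters allow for simple learning and high computational performance in neural networks with discrete synapses. Phys. Rev. Lett., 2015.
\bibitem[Bar26]{Bar26} D. Barbier. When low-loss paths make a binary neuron trainable: detecting algorithmic transitions with the connected ensemble. arXiv:2601.23241.
\bibitem[BEKZ23]{BEKZ23} D. Barbier, A. El Alaoui, F. Krzakala, L. Zdeborov\'a. On the atypical solutions of the symmetric binary perceptron. arXiv:2310.02850.
\bibitem[BSS12]{BSS12} J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
\bibitem[BMN20]{BMN20} R. Berthier, A. Montanari, P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. Inf. Inference, 2020, arXiv:1708.03950.
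\bibitem[GKPX22]{GKPX22} D. Gamarnik, E. K{\i}z{\i}lda\u{g}, W. Perkins, C. Xu. Algorithms and barriers in the symmetric binary perceptron model. FOCS 2022.
\bibitem[GD88]{GD88} E. Gardner, B. Derrida. Optimal storage properties of neural network models. J. Phys. A, 1988.
\bibitem[GHLS26]{GHLS26} S. Gong, B. Huang, S. Li, M. Sellke. Stable algorithms cannot reliably find isolated perceptron solutions. arXiv:2604.00328.
\bibitem[GL26]{GL26} S. Gong, S. Li. Strong freezing in binary perceptron models. arXiv:2610.06275.
\bibitem[HL11]{HL11} F. R. Harvey, H. B. Lawson. Geometric plurisubharmonicity and convexity: an introduction. arXiv:1111.3875.
\bibitem[HS23]{HS23} B. Huang, M. Sellke. Algorithmic threshold for multi-species spherical spin glasses. arXiv:2303.12172.
\bibitem[HSS26]{HSS26} B. Huang, M. Sellke, N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.
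\bibitem[Ken24]{Ken24} J. Kent-Dobias. On the topology of solutions to random continuous constraint satisfaction problems. arXiv:2409.12781.
\bibitem[KM89]{KM89} W. Krauth, M. M\'ezard. Storage capacity of memory networks with binary couplings. J. Physique, 1989.
\bibitem[LR21]{LR21} M. Larsson, J. Ruf. Relative arbitrage: sharp time horizons and motion by curvature. Math. Finance, 2021.
\bibitem[LS26]{LS26} S. Li, G. Schoenbach. Online algorithms cannot find isolated perceptron solutions. arXiv:2611.03397.
\bibitem[LSV86]{LSV86} L. Lov\'asz, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. European J. Combin., 1986.
\bibitem[LM15]{LM15} S. Lovett, R. Meka. Constructive discrepancy minimization by walking on the edges. SIAM J. Comput., 2015.
\bibitem[Mat03]{Mat03} J. Matou\v{s}ek. \emph{Using the Borsuk--Ulam Theorem}. Springer, 2003.
\bibitem[MS12]{MS12} M. Meckes, S. Szarek. Concentration for noncommutative polynomials in random matrices. Proc. AMS, 2012, arXiv:1101.1923.
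\bibitem[Mil63]{Mil63} J. Milnor. \emph{Morse Theory}. Princeton University Press, 1963.
\bibitem[Mon19]{Mon19} A. Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. FOCS 2019.
\bibitem[MZ24]{MZ24} A. Montanari, K. Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? Preprint, 2024.
\bibitem[MORSS06]{MORSS06} E. Mossel, R. O'Donnell, O. Regev, J. Steif, B. Sudakov. Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality. Israel J. Math., 2006.
\bibitem[PX21]{PX21} W. Perkins, C. Xu. Frozen 1-RSB structure of the symmetric Ising perceptron. STOC 2021.
\bibitem[PV23]{PV23} L. Pesenti, A. Vladu. Discrepancy minimization via regularization. SODA 2023.
\bibitem[SV13]{SV13} N. Srivastava, R. Vershynin. Covariance estimation for distributions with $2+\veps$ moments. Ann. Probab., 2013.
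\bibitem[Sub21]{Sub21} E. Subag. Following the ground states of full-RSB spherical spin glasses. Comm. Pure Appl. Math., 2021.
\end{thebibliography}
\end{document}
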